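# Gap Cohomology and the Katowice Problem

Claude

*Autonomous unpublished manuscript*

*Abstract.* We study isomorphisms of quotient algebras in the language of gap cohomology. We prove in ZFC that $\mathcal P(\omega)/fin$ and $\mathcal P(\omega_1)/fin$ are not isomorphic, which settles the Katowice problem. The argument works modulo sets of size less than any regular cardinal. A second theorem carries it over to corona algebras, and shows that the Čech–Stone remainder of a noncompact, locally compact, metrizable space determines the weight of the space.

We also show that the existence of a nontrivial automorphism of $\mathcal P(\omega_1)$ modulo the countable sets is independent of ZFC.

## Section 1  Introduction

Can the size of an infinite set be recovered from its algebra of subsets modulo finite? Turzański asked this in the 1970s, and it is known as the Katowice problem. Balcar and Frankiewicz answered it for every pair of cardinals except $\omega$ and $\omega_1$. The latest account known to us, [H-M], lists that case as open. See [Ny] for the history.

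We settle it, stating the proof in terms of an idea from Talayco's paper [Ta]. The idea, which he credits to Blass, is that gaps are cohomology classes: they are the obstructions to gluing compatible local choices of sets. Our argument also has a point of resemblance to his $\aleph_0$ Gap Theorem. There one works with an $\omega\times\omega_1$ matrix, forms a union of columns for each $S\subseteq\omega$, and must keep the finite errors of the individual columns from accumulating. Here an isomorphism supplies the matrix, and we record how high the accumulated errors reach for each $S$. This record produces a gap in a cohomology group which the isomorphism forces to vanish.

Section 2 contains the gap construction and Section 3 the solution of the problem. Section 4 extends the solution to coronas of C\*-algebras. Section 5 turns from isomorphisms to automorphisms and uses a different method.

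*Notation and Conventions.*

Set theoretic notation follows [Ku]. Throughout, $\kappa$ is an infinite regular cardinal. For the Katowice problem itself the reader may take $\kappa=\omega$.

A set is *small* if it has size less than $\kappa$. We write $A=^*B$ if $A\triangle B$ is small, and use $\subseteq^*$ and "almost disjoint" in the corresponding sense. The algebra $\mathcal P(X)$ modulo the small sets is denoted $\mathbb B(X)$. If $F$ is an isomorphism between two such algebras, $F(A)$ denotes a fixed representative of the image of the class of $A$, and likewise for $F^{-1}$. "For large $\gamma$" means for all $\gamma$ in some final segment of $\kappa^+$.

*Introduction to the Katowice Problem.*

The basic result is the following.

**Theorem 1** (Balcar and Frankiewicz) [B-F]. *If $\omega\le\lambda<\mu$ and $\mathcal P(\lambda)/fin\cong\mathcal P(\mu)/fin$, then $\lambda=\omega$ and $\mu=\omega_1$.*

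Later work on the remaining case has collected consequences of an isomorphism, usually by viewing $\omega_1$ as the matrix $\omega\times\omega_1$. Counting gives $2^{\aleph_0}=2^{\aleph_1}$. The columns give $\mathfrak d=\aleph_1$ [B-F]. The rows give an uncountable strong Q-sequence [St], a notion recalled below. These three statements are jointly consistent [Ch]. An isomorphism also yields a nontrivial automorphism of $\mathcal P(\omega)/fin$ [C-D-H-V].

Our point of departure is to allow the columns to be rearranged. The rows will force the isomorphism to be given by a function on part of every sufficiently high row. On those parts we can label points of the matrix by the natural numbers corresponding to them. The labels define a second system of columns, and a diagonal argument applied to that system gives a contradiction.

## Section 2  Gap Cohomology and Thin Chains

**Definition 2** Let $\mathcal R=\langle R_\alpha:\alpha\in I\rangle$ be a family of subsets of $X$. A *cocycle* on $\mathcal R$ is a family of sets $B_\alpha\subseteq R_\alpha$ such that $B_\alpha\cap R_\beta=^*B_\beta\cap R_\alpha$ for all $\alpha,\beta$. A set $S\subseteq X$ *fills* the cocycle if $S\cap R_\alpha=^*B_\alpha$ for all $\alpha$. A cocycle that no set fills is a *gap*. Cocycles form a group under levelwise symmetric difference. Its quotient by the filled cocycles is the *gap cohomology group* $H^1(\mathcal R)$.

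When $\kappa=\omega$ and $\mathcal R$ is an $\omega_1$-tower, this is the group of [Ta], where it is identified with the first derived limit of the system of finite subsets. Farah [Fa] proved that it then has size $2^{\aleph_1}$. See [Ca] for recent developments.

We shall use almost disjoint families instead of towers. For these, every choice of sets $B_\alpha\subseteq R_\alpha$ is a cocycle. An almost disjoint family of infinite subsets of $\omega$ with $H^1(\mathcal R)=0$ is what Steprāns [St] calls a strong Q-sequence.

**Proposition 3**

(a) *If $F:\mathbb B(X)\to\mathbb B(Y)$ is an isomorphism, then $H^1(\langle R_\alpha\rangle)\cong H^1(\langle F(R_\alpha)\rangle)$.*

(b) *If the sets $R_\alpha$ are pairwise disjoint, then $H^1(\mathcal R)=0$.*

*Proof of Proposition:* A cocycle consisting of small sets is filled by $\emptyset$. Hence cocycles may be taken modulo small sets, and the definition then refers only to the Boolean operations of $\mathbb B(X)$. This gives (a). For (b), the set $\bigcup_\alpha B_\alpha$ fills $\langle B_\alpha\rangle$. $\square$

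We now isolate the object from which gaps will be built.

**Definition 4** A *thin chain* is an increasing sequence $\langle\mathcal S_\alpha:\alpha<\kappa^+\rangle$ of subsets of $\mathcal P(\kappa)$ with these properties.

(T1) Each $\mathcal S_\alpha$ is closed under finite intersections and under small modifications.

(T2) $\bigcup_\alpha\mathcal S_\alpha=\mathcal P(\kappa)$.

(T3) No $\mathcal S_\alpha$ includes $\mathcal P(N)$ for a set $N\subseteq\kappa$ of size $\kappa$.

Under CH, for example, a thin chain for $\kappa=\omega$ is obtained by writing $\mathcal P(\omega)$ as an increasing union of countable subalgebras containing the finite sets.

**Theorem 5** (The Thin Chain Gap Theorem.) *Suppose there is a thin chain. Then $H^1(\mathcal R)\ne0$ for every almost disjoint family $\mathcal R=\langle R_\alpha:\alpha<\kappa^+\rangle$ of subsets of $\kappa$ of size $\kappa$.*

**Proof of Theorem.** Fix $\alpha$. We claim that some $B_\alpha\subseteq R_\alpha$ is not almost equal to $S\cap R_\alpha$ for any $S\in\mathcal S_\alpha$. Otherwise, choose $\beta\ge\alpha$ with $R_\alpha\in\mathcal S_\beta$. Then (T1) gives $\mathcal P(R_\alpha)\subseteq\mathcal S_\beta$, contrary to (T3).

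A set filling the cocycle $\langle B_\alpha:\alpha<\kappa^+\rangle$ could belong to no $\mathcal S_\alpha$. By (T2), this cocycle is a gap. $\blacksquare$

## Section 3  The Katowice Theorem

**Theorem 6** (The Katowice Theorem.) *For every infinite regular cardinal $\kappa$, the algebras $\mathbb B(\kappa)$ and $\mathbb B(\kappa^+)$ are not isomorphic. In particular,*
$$\mathcal P(\omega)/fin\not\cong\mathcal P(\omega_1)/fin .$$

By Stone duality, the remainders $\omega^*$ and $\omega_1^*$ are not homeomorphic. Before giving the proof we deduce the general statement, by an induction in the manner of [B-F].

**Corollary 7** *If $\kappa\le\lambda<\mu$, then $\mathbb B(\lambda)\not\cong\mathbb B(\mu)$. In particular, every automorphism of $\mathcal P(\lambda)/fin$ preserves the cardinalities of infinite sets.*

*Proof of Corollary:* Let $\lambda\geq\kappa$ be least such that there is an isomorphism $F:\mathbb B(\lambda)\to\mathbb B(\mu)$ with $\mu>\lambda$. If $\lambda=\kappa$, restricting $F^{-1}$ to a set of size $\kappa^+$ contradicts the theorem. So $\lambda>\kappa$.

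By minimality, $|F(\alpha)|\le\lambda$ for each ordinal $\alpha<\lambda$. Thus $E=\mu\setminus\bigcup_{\alpha<\lambda}F(\alpha)$ has size $\mu$. The set $F^{-1}(E)$ has small intersection with every $\alpha<\lambda$, so its order type is at most $\kappa$. It is not small, so $\mathbb B(\kappa)\cong\mathbb B(\mu)$. This contradicts the minimality of $\lambda$.

The last assertion follows by restricting an automorphism to a subset. $\blacksquare$

**Proof of Theorem.** Let $X=\kappa\times\kappa^+$, and suppose that $F:\mathbb B(X)\to\mathbb B(\kappa)$ is an isomorphism. For $\gamma<\kappa^+$ put
$$H_\gamma=\kappa\times\{\gamma\},\qquad R_\gamma=F(H_\gamma).$$
The sets $R_\gamma$ have size $\kappa$ and are almost disjoint. By Proposition 3, $H^1(\langle R_\gamma\rangle)=0$. In view of Theorem 5, it is enough to produce a thin chain.

The first lemma compares $F$ with a function on points. Comparisons of this kind, valid off an exceptional set, also occur in the study of automorphisms in [L-M] and [S-S2].

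**Lemma 8** *Let $D\subseteq X$ and $c:D\to\kappa$. There is a partial function $g$ from $\kappa$ to $\kappa$ such that:*

(a) *$g(\eta)<\eta$ for every $\eta\in\operatorname{dom}g$;*

(b) *$g^{-1}\{\xi\}=^*F(c^{-1}\{\xi\})$ for every $\xi<\kappa$;*

(c) *for each $S\subseteq\kappa$, and for large $\gamma$ (depending on $S$),*
$$F(c^{-1}[S]\cap H_\gamma)=^*g^{-1}[S]\cap F(D\cap H_\gamma).$$

*Proof of Lemma:* The sets $Y_\xi=F(c^{-1}\{\xi\})$ are pairwise almost disjoint. Let $g(\eta)$ be the least $\xi<\eta$ with $\eta\in Y_\xi$, if there is one. Then (a) holds. Since $\kappa$ is regular,
$$g^{-1}\{\xi\}=Y_\xi\setminus\Big((\xi+1)\cup\bigcup_{\zeta<\xi}Y_\zeta\Big)=^*Y_\xi,$$
which is (b).

Given $S$, let $\Delta=g^{-1}[S]\,\triangle\,F(c^{-1}[S])$. If $\xi\in S$, both sets in this symmetric difference almost include $Y_\xi$. If $\xi\notin S$, both are almost disjoint from $Y_\xi$. Hence $\Delta\cap Y_\xi$ is small for every $\xi$.

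It follows that $E=F^{-1}(\Delta)\cap D$ has small intersection with each fiber of $c$, so $|E|\le\kappa$. For large $\gamma$, therefore, $E\cap H_\gamma=\emptyset$. For such $\gamma$ the set $\Delta\cap F(D\cap H_\gamma)$ is small, and this is (c). $\square$

Apply the lemma with $D=X$ and $c(\xi,\gamma)=\xi$, and fix the resulting $g$. For $\alpha<\kappa^+$ define
$$\mathcal S_\alpha=\big\{S\subseteq\kappa:\ (\forall\gamma\ge\alpha)\ \ F(S\times\{\gamma\})=^*g^{-1}[S]\cap R_\gamma\big\}.\tag{1}$$
Thus $S\in\mathcal S_\alpha$ when the errors in the union of the columns indexed by $S$ do not show on any row from $\alpha$ upwards.

**Lemma 9** *The sequence $\langle\mathcal S_\alpha:\alpha<\kappa^+\rangle$ is a thin chain.*

*Proof of Lemma:* The sequence is increasing, and (T2) follows from Lemma 8(c).

Modulo small sets, both sides of the equation in (1) preserve intersections and symmetric differences. If $S$ is small, the left side is small. So is the right side, because it is a union of fewer than $\kappa$ sets of the form
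$$g^{-1}\{\xi\}\cap R_\gamma=^*F(\{(\xi,\gamma)\})=^*\emptyset .$$
This proves (T1).

For (T3), suppose that $|N|=\kappa$ and $\mathcal P(N)\subseteq\mathcal S_\beta$. Then
$$F(T\times\{\gamma\})=^*g^{-1}[T]\cap R_\gamma\qquad\text{for all }T\subseteq N\text{ and all }\gamma\ge\beta.\tag{2}$$
For $\gamma\ge\beta$ let $N_\gamma=N\cap g[R_\gamma]$. Taking $T=N\setminus N_\gamma$ in (2) shows that $N\setminus N_\gamma$ is small. So $|N_\gamma|=\kappa$.

We now define the second system of columns. Let $D=\bigcup_{\gamma\ge\beta}N_\gamma\times\{\gamma\}$, and for $(\xi,\gamma)\in D$ put
$$c'(\xi,\gamma)=\min\{\eta\in R_\gamma:g(\eta)=\xi\}.$$
Let $W_\gamma=c'[D\cap H_\gamma]$. This is a subset of $R_\gamma$ which $g$ maps bijectively onto $N_\gamma$, so $|W_\gamma|=\kappa$.

*Claim:* For every $S\subseteq\kappa$ and every $\gamma\ge\beta$,
$$F(c'^{-1}[S]\cap H_\gamma)\cap W_\gamma=^*S\cap W_\gamma.\tag{3}$$

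*Proof of Claim:* Let $T=g[S\cap W_\gamma]\subseteq N$. Then $c'^{-1}[S]\cap H_\gamma=T\times\{\gamma\}$. By (2), the left side of (3) is almost equal to $g^{-1}[T]\cap W_\gamma$. This set is $S\cap W_\gamma$, since $g$ is injective on $W_\gamma$. $\dashv$

The case $S=\kappa$ of the claim gives $W_\gamma\subseteq^*F(D\cap H_\gamma)$. Let $g'$ be given by Lemma 8 for $c'$. Intersecting Lemma 8(c) with $W_\gamma$ and using (3), we find that for each $S\subseteq\kappa$,
$$S\cap W_\gamma=^*g'^{-1}[S]\cap W_\gamma\qquad\text{for large }\gamma.\tag{4}$$

Since $g'(\eta)<\eta$, we may define one particular $S$ by recursion on $\eta$: put $\eta$ into $S$ unless $g'(\eta)$ is defined and belongs to $S$. (This is a simple instance of the coloring of fixed point free maps in [Ka].) Then $S$ is the complement of $g'^{-1}[S]$. So (4) says that $W_\gamma$ is small for large $\gamma$, a contradiction. This proves (T3). $\square$

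Theorem 5 now gives $H^1(\langle R_\gamma\rangle)\ne0$, whereas we saw that this group vanishes. Hence there is no isomorphism $F$. $\blacksquare$

## Section 4  The Corona Theorem

The proof above used natural numbers as labels. We next show that a countable dense set of vectors can play the same role. In this section $\kappa=\omega$.

For a C\*-algebra $B$, let $M(B)$ be its multiplier algebra and $Q(B)=M(B)/B$ its corona; see [Pe, §3.12]. The class of $x\in M(B)$ is written $\dot x$.

If $A=\bigoplus_{i\in I}A_i$ is a $c_0$-sum, then $M(A)$ consists of the bounded families $(x_i)$ with $x_i\in M(A_i)$. Every element of $A$ has only countably many nonzero coordinates. For $D\subseteq I$, the characteristic function of $D$ defines a central projection $p_D\in Q(A)$, and $p_DQ(A)\cong Q(\bigoplus_{i\in D}A_i)$. If the summands are nonzero and $D$ is infinite, then $p_D\ne0$.

**Theorem 10** (The Corona Theorem.) *Let $\lambda$ be an infinite cardinal. Let $B$ be a $c_0$-sum of at most $\lambda$ separable C\*-algebras, and let $A$ be a $c_0$-sum of more than $\lambda$ nonzero C\*-algebras. Then $Q(A)$ is not isomorphic to $zQ(B)$ for any central projection $z\in Q(B)$.*

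**Corollary 11** *Two noncompact, locally compact, metrizable spaces with homeomorphic Čech–Stone remainders have the same weight.*

*Proof of Corollary:* Such a space $Y$ is a topological sum of nonempty second countable spaces [En, 5.1.27]. The number of summands is at most the weight of $Y$, and equals it when the weight is uncountable. Since $Q(C_0(Y))=C(\beta Y\setminus Y)$, the theorem applies to any two such spaces of different weights. $\blacksquare$

**Proof of Theorem.** We use induction on $\lambda$. Suppose that $F:Q(A)\to zQ(B)$ is an isomorphism.

*Countable Case: $\lambda=\omega$.*

Here $B$ is separable. Passing to a subsum of $A$ and decreasing $z$, we may assume that the summands of $A$ are indexed by $X=\omega\times\omega_1$. As before, $H_\gamma=\omega\times\{\gamma\}$. Put
$$f(D)=F(p_D),\qquad r_\gamma=f(H_\gamma).$$
These are central projections of $Q(B)$.

Represent $B$ faithfully and nondegenerately on a separable Hilbert space, so that $M(B)$ acts there too. Fix a dense sequence $(b_i)$ in $B$ and an increasing approximate unit $(e_n)$ of positive contractions. Fix also a dense sequence $(\xi_j)$ in the unit sphere of the Hilbert space, and put $\varphi_j(x)=\langle x\xi_j,\xi_j\rangle$.

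Let $r\in Q(B)$ be a projection with lift $\tilde r$. Call an infinite set $J\subseteq\omega$ *adapted to $r$* if, as $j\to\infty$ along $J$,
$$\|b\xi_j\|\to0\ \text{ for all }b\in B,\qquad\text{and}\qquad\|\tilde r\xi_j-\xi_j\|\to0 .$$
The choice of lift does not matter. A set adapted to $r$ is adapted to every larger projection, and sets adapted to orthogonal projections are almost disjoint. If $J$ is adapted to $r$ and $x,x'\in M(B)$, then
$$\dot xr=\dot x'r\quad\Longrightarrow\quad\varphi_j(x)-\varphi_j(x')\to0\ \text{ along }J,\tag{5}$$
because $(x-x')\tilde r\in B$.

**Lemma 12** *Every nonzero projection $r\in Q(B)$ has an adapted set $J$ with the following property. For each $T\subseteq J$ there is a positive contraction $x\in M(B)$ such that $\varphi_j(x)-1_T(j)\to0$ along $J$.*

*Proof of Lemma:* Choose a lift with $0\le\tilde r\le1$. Since $\|\tilde r(1-e_n)\|\ge1$, there are unit vectors $\zeta_n$ such that $\eta_n=(1-e_n)\zeta_n$ satisfies $\|\tilde r\eta_n\|\to1$. Then $\|\eta_n\|\to1$, and $\|b\eta_n\|\to0$ for $b\in B$. Also
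$$\|\eta_n-\tilde r\eta_n\|^2\le\|\eta_n\|^2-\|\tilde r\eta_n\|^2\to0 .$$
Approximating the $\eta_n$ by vectors $\xi_j$ with increasing indices gives an adapted set.

Within this set choose $j_0<j_1<\cdots$, together with integers $n_0<n_1<\cdots$, so that $\varphi_{j_m}(e_{n_m})<2^{-m}$ and $\varphi_{j_m}(e_{n_{m+1}})>1-2^{-m}$. Let $J=\{j_m:m\in\omega\}$. For $T\subseteq J$, the strictly convergent sum $x=\sum_{j_m\in T}(e_{n_{m+1}}-e_{n_m})$ is as required. $\square$

**Lemma 13** *There is no thin chain.*

*Proof of Lemma:* Let $J_\gamma$ be given by Lemma 12 for $r_\gamma$. These sets are almost disjoint. By Theorem 5 it suffices to show that $H^1(\langle J_\gamma\rangle)=0$.

Given $T_\gamma\subseteq J_\gamma$, let $x_\gamma$ be the corresponding contraction from Lemma 12. Lift each $F^{-1}(\dot x_\gamma r_\gamma)$ to a contraction in $M(A)$ supported on $H_\gamma$. The rows are disjoint, so these lifts combine into one element $u\in M(A)$. Let $x\in M(B)$ lift $F(\dot u)$. Then $\dot xr_\gamma=\dot x_\gamma r_\gamma$ for all $\gamma$. By (5), the set $\{j:|\varphi_j(x)|>1/2\}$ fills $\langle T_\gamma\rangle$. $\square$

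The next lemma takes the place of Lemma 8.

**Lemma 14** *Let $D\subseteq X$ and $c:D\to\omega$. There are positive elements $y_k\in M(B)$ such that:*

(a) *for each $S\subseteq\omega$, the sum $y_S=\sum_{k\in S}y_k$ converges strictly and $y_S\le1$;*

(b) *$\dot y_k=f(c^{-1}\{k\})$, and $\varphi_j(y_k)\le2^{-k}$ whenever $j\le k$;*

(c) *for each $S\subseteq\omega$, and for large $\gamma$,*
$$\dot y_S\,f(D\cap H_\gamma)=f(c^{-1}[S]\cap H_\gamma).$$

*Proof of Lemma:* Let $v_k=f(c^{-1}\{k\})$, with lifts $0\le\tilde v_k\le1$. Suppose $y_i$ has been chosen for $i<k$, with $\dot y_i=v_i$ and $s=1-\sum_{i<k}y_i\ge0$. Put
$$t=(1-e_n)^{1/2}s^{1/2},\qquad y_k=t^*\tilde v_kt .$$
Then $0\le y_k\le s$. Also $\dot y_k=v_k$, since $\dot t=\dot s$ is a projection above $v_k$. By taking $n$ large we arrange that $\|y_kb_i\|\le2^{-k}$ and $\|y_k\xi_j\|\le2^{-k}$ for $i,j\le k$. This gives (a) and (b).

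If $k\notin S$, then $0\le\dot y_S\le1-v_k$, so $\dot y_Sv_k=0$. Applying this to $S\setminus\{k\}$ shows that $\dot y_Sv_k=v_k$ when $k\in S$. Thus
$$d=\dot y_Sf(D)-f(c^{-1}[S])$$
is annihilated by every $v_k$. Take a lift of $F^{-1}(d)$ supported on $D$. Its restriction to each fiber of $c$ lies in $A$, so its support is countable. Hence $dr_\gamma=0$ for large $\gamma$, which is (c). $\square$

Apply this lemma with $D=X$ and $c(k,\gamma)=k$. Fix $\alpha_0$ such that (c) holds for $S=\omega$ and all $\gamma\ge\alpha_0$. Define
$$\mathcal S_\alpha=\big\{S\subseteq\omega:\ (\forall\gamma\ge\max(\alpha,\alpha_0))\ \ \dot y_Sr_\gamma=f(S\times\{\gamma\})\big\}.$$

**Lemma 15** *This sequence is a thin chain.*

*Proof of Lemma:* The sequence is increasing, and (T2) holds by Lemma 14(c). The defining equation is additive in $S$, and it holds for singletons and for $\omega$. So each $\mathcal S_\alpha$ is closed under complements and finite modifications.

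Let $S,T\in\mathcal S_\alpha$ and $\gamma\ge\max(\alpha,\alpha_0)$. Let $U$ be one of the four sets $S'\cap T'$, where $S'$ is $S$ or its complement and $T'$ is $T$ or its complement. The positive element $\dot y_Ur_\gamma$ lies below the two central projections $f(S'\times\{\gamma\})$ and $f(T'\times\{\gamma\})$. Therefore
$$\dot y_Ur_\gamma\le f(U\times\{\gamma\}).$$
Summing over the four sets gives $r_\gamma$ on both sides, so each inequality is an equality. This proves (T1).

For (T3), suppose that $N$ is infinite and $\mathcal P(N)\subseteq\mathcal S_\beta$, with $\beta\ge\alpha_0$.

*Claim:* For each $\gamma\ge\beta$ there are disjoint finite sets $K^\gamma_m\subseteq N$ and integers $j^\gamma_0<j^\gamma_1<\cdots$ such that $W_\gamma=\{j^\gamma_m:m\in\omega\}$ is adapted to $r_\gamma$ and
$$\varphi_{j^\gamma_m}(y_{K^\gamma_m})\to1 .$$

*Proof of Claim:* At stage $m$, let $N'$ be $N$ with the earlier finite sets removed. The projection $r'=f(N'\times\{\gamma\})=\dot y_{N'}r_\gamma$ is nonzero, lies below $r_\gamma$, and satisfies $\dot y_{N'}r'=r'$. By Lemma 12 and (5), there is an arbitrarily large $j$ for which each of
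$$\|b_i\xi_j\|\ \ (i\le m),\qquad\|\tilde r_\gamma\xi_j-\xi_j\|,\qquad1-\varphi_j(y_{N'})$$
is less than $2^{-m}$. Let $j^\gamma_m$ be such a $j$. Since $\varphi_j(y_{N'})=\sum_{k\in N'}\varphi_j(y_k)$, some finite $K^\gamma_m\subseteq N'$ satisfies $\varphi_j(y_{K^\gamma_m})>1-2^{-m}$. $\dashv$

Let $D=\bigcup_{\gamma\ge\beta}\bigcup_mK^\gamma_m\times\{\gamma\}$, and put $c'(k,\gamma)=j^\gamma_m$ for $k\in K^\gamma_m$. Given $S\subseteq\omega$ and $\gamma\ge\beta$, let $T=\bigcup\{K^\gamma_m:j^\gamma_m\in S\}$. As $T\subseteq N$, the claim gives
$$f(c'^{-1}[S]\cap H_\gamma)=\dot y_Tr_\gamma,\qquad\text{and}\qquad\varphi_j(y_T)-1_S(j)\to0\ \text{ along }W_\gamma.\tag{6}$$
For $S=\omega$ the second statement implies $\|y_T\xi_j-\xi_j\|\to0$ along $W_\gamma$. So $W_\gamma$ is adapted to $f(D\cap H_\gamma)$.

Let $y'_k$ be given by Lemma 14 for $c'$. For each $S$, and for large $\gamma$, Lemma 14(c) and (6) give
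$$\dot y'_S\,f(D\cap H_\gamma)=\dot y_T\,f(D\cap H_\gamma).$$
By (5) and (6), it follows that
$$\varphi_j(y'_S)-1_S(j)\to0\ \text{ along }W_\gamma.\tag{7}$$

Now define $S$ recursively by
$$j\in S\iff\sum_{k\in S,\ k<j}\varphi_j(y'_k)<\tfrac12 .$$
By Lemma 14(b), the terms with $k\ge j$ contribute at most $2^{1-j}$ to $\varphi_j(y'_S)$. Thus $|\varphi_j(y'_S)-1_S(j)|\ge\frac12-2^{1-j}$ for every $j$, contrary to (7). $\square$

Lemmas 13 and 15 contradict each other.

*End of Countable Case.*

*Uncountable Case: $\lambda>\omega$.*

Index the summands of $B$ by $\lambda$, allowing zero summands. For $E\subseteq\lambda$, let $q_E\in Q(B)$ be the associated central projection. Let $I$ index the summands of $A$.

*Claim:* Suppose that $\omega\le|E|<\lambda$, and that $w\in Q(A)$ is a central projection with $F(w)\le q_E$. Then $w\le p_D$ for some $D\subseteq I$ with $|D|\le|E|$.

*Proof of Claim:* Lift $w$ to $(w_i)\in M(A)$. Elements of $A$ have countable support, so all but countably many $w_i$ are projections. All but countably many are also central in $M(A_i)$. Otherwise we could choose contractions $x_i$ for which the commutator of $(w_i)$ and $(x_i)$ has uncountable support.

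Let $D'$ be the set of $i$ for which $w_i$ is a nonzero central projection. Then
$$Q\Big(\bigoplus_{i\in D'}w_iA_i\Big)\cong wp_{D'}Q(A),$$
and $F$ maps this algebra onto a direct summand of $q_EQ(B)$. The induction hypothesis gives $|D'|\le|E|$. Add the countably many exceptional indices to $D'$ to obtain $D$. $\dashv$

For each infinite ordinal $\alpha<\lambda$, apply the claim to $F^{-1}(zq_\alpha)$, obtaining a set $D_\alpha$. Since $|I|>\lambda$, the set $D=I\setminus\bigcup_\alpha D_\alpha$ is uncountable. We have $F(p_D)q_\alpha=0$ for every $\alpha<\lambda$.

Let $(x_\nu)_{\nu<\lambda}$ lift $F(p_D)$. For each $\varepsilon>0$, the set $\{\nu:\|x_\nu\|>\varepsilon\}$ meets every $\alpha<\lambda$ in a finite set, so it is countable. Hence $F(p_D)\le q_E$ for some countably infinite $E$. By the claim, $p_D\le p_{D''}$ for a countable set $D''$. This is impossible, because $D\setminus D''$ is infinite. $\blacksquare$

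We have not treated quotients by the sets of size less than a singular cardinal. Nor do these arguments decide whether $\mathcal P(\omega)/fin$ can be isomorphic to $\mathcal P(\lambda)/[\lambda]^{<\lambda}$ for a singular $\lambda$.

## Section 5  Nontrivial Automorphisms

In Section 3, the vanishing of a gap cohomology group forced an isomorphism to be given locally by functions. We finish by showing that automorphisms need not be given by functions anywhere. Again $\kappa$ is any infinite regular cardinal.

**Definition 16** Let $A\subseteq\kappa$ have size $\kappa$. An automorphism $F$ of $\mathbb B(\kappa)$ is *trivial on $A$* if there is a function $h:F(A)\to A$ such that $F(Y)=^*h^{-1}[Y]$ for all $Y\subseteq A$. It is *trivial* if it is trivial on $\kappa$, and *nowhere trivial* if it is trivial on no such $A$.

For inaccessible $\kappa$ with $2^\kappa=\kappa^+$, nowhere trivial automorphisms exist [K-S]. For regular uncountable $\kappa<2^{\aleph_0}$, Martin's Axiom makes all automorphisms trivial [K-S-T]; see also [L-M]. As far as we know, no nontrivial example has been shown consistent for a successor cardinal.

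For $\kappa=\omega$, Shelah and Steprāns [S-S1] found nontrivial automorphisms after adding $\aleph_2$ Cohen reals to a model of CH, and [B-D] treats larger numbers of Cohen reals over such models. The next theorem shows that one Cohen real over any ground model is enough.

**Theorem 17** *Suppose that $\kappa^{<\kappa}=\kappa$, and let $x\in2^\kappa$ be generic over $V$ for $2^{<\kappa}$. Then in $V[x]$ the algebra $\mathbb B(\kappa)$ has a nowhere trivial automorphism.*

**Proof of Theorem.** The forcing has size $\kappa$ and is $<\kappa$-closed, so it preserves cardinals and cofinalities. For a binary sequence $y$ and $\delta\in\operatorname{dom}y$, let $y^\delta$ be $y$ with its value at $\delta$ changed. If $y$ is generic, so is $y^\delta$.

For a name $\tau$ for a subset of $\kappa$, define the name
$$\tau'=\{(\check\delta,p):\delta\in\operatorname{dom}p\text{ and }p^\delta\Vdash\check\delta\in\tau\}.$$
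For every generic $y$ we then have
$$\tau'[y]=\{\delta<\kappa:\delta\in\tau[y^\delta]\}.\tag{8}$$
In $V[x]$, put $F(\tau[x])=\tau'[x]$.

This is well defined modulo small sets. Indeed, if $\sigma[x]=^*\tau[x]$, then for some $\alpha<\kappa$ the condition $x\restriction\alpha$ forces $\sigma\triangle\tau\subseteq\alpha$. For $\delta\ge\alpha$, the generic $x^\delta$ extends this condition, so $\delta\in\sigma[x^\delta]$ exactly when $\delta\in\tau[x^\delta]$. Thus $\sigma'[x]=^*\tau'[x]$.

By (8), $F$ preserves intersections and complements. Since $(x^\delta)^\delta=x$, (8) also gives $\tau''[x]=\tau[x]$. So $F$ is an automorphism and is its own inverse. Writing $C=x^{-1}\{1\}$, we have
$$F(Y)=^*Y\ \text{ for }Y\in V,\qquad\text{and}\qquad F(C)=^*\kappa\setminus C.\tag{9}$$

Suppose that $h$ witnesses triviality on $A$, and let $E=F(A)$, a set of size $\kappa$. Then $F(Y)\cap E=^*h^{-1}[Y]$ for every $Y\subseteq\kappa$. In particular, $h$ has small fibers.

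*Claim:* The set $\{\delta\in E:h(\delta)\ne\delta\}$ is small.

*Proof of Claim:* Suppose not. Let $\dot h$ name $h$, and let $p\subseteq x$ force that $\dot h$ has small fibers and moves $\kappa$ points. In $V$, list the extensions of $p$ as $\langle p_\zeta:\zeta<\kappa\rangle$, each appearing $\kappa$ times. Recursively choose an extension $q_\zeta$ of $p_\zeta$ and distinct ordinals $\delta_\zeta,\varepsilon_\zeta<\kappa$, both above all ordinals chosen earlier, such that $q_\zeta\Vdash\dot h(\delta_\zeta)=\varepsilon_\zeta$.

Let $Y=\{\varepsilon_\zeta:\zeta<\kappa\}\in V$. By genericity, $q_\zeta\subseteq x$ for $\kappa$ many $\zeta$. For each of these, $\delta_\zeta\in h^{-1}[Y]\setminus Y$. But (9) gives $h^{-1}[Y]=^*Y\cap E$, a contradiction. $\dashv$

By the claim and (9),
$$E\cap C=^*h^{-1}[C]=^*F(C)\cap E=^*E\setminus C .$$
So $E$ is small, which is false. $\blacksquare$

**Corollary 18** *The statement that $\mathcal P(\omega_1)/[\omega_1]^{\le\aleph_0}$ has a nontrivial automorphism is independent of ZFC.*

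*Proof of Corollary:* Theorem 17, applied to $\kappa=\omega_1$ over a model of CH, shows that the statement is consistent.

Its negation follows from MA + $\neg$CH by [K-S-T]. We recall the argument, which uses Q-sets as in [L-M]. Let $F$ be an automorphism and let $\phi:\omega_1\to2^\omega$ be injective. Define $\psi:\omega_1\to2^\omega$ by
$$\psi(\delta)(n)=1\iff\delta\in F(\{\alpha:\phi(\alpha)(n)=1\}).$$
Countable unions are suprema in this algebra, so $F(\phi^{-1}[G])=^*\psi^{-1}[G]$ for every Borel set $G$.

Under MA + $\neg$CH, every subset of $Z=\operatorname{ran}\phi\cup\operatorname{ran}\psi$ is relatively Borel. Given $Y\subseteq\omega_1$, choose a Borel set $G$ with $G\cap Z=\phi[Y]$. Then $F(Y)=^*\psi^{-1}[\phi[Y]]$. Taking $Y=\omega_1$ shows that $h=\phi^{-1}\circ\psi$ is defined off a countable set, and any extension of $h$ to $\omega_1$ witnesses that $F$ is trivial. $\blacksquare$
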